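\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\sgn}{\operatorname{sgn}}

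\begin{document}

\title{Three Candidate Plurality is Stablest for Small Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $\rho_0<1$ with the following property. For every correlation $\rho\in(\rho_0,1)$ and every $n\geq2$, the unique most noise stable partition of $\R^n$ into three sets of equal Gaussian measure consists of three $120$ degree sectors. So the Standard Simplex Conjecture for three sets and the Plurality is Stablest Conjecture for three candidates hold at every sufficiently small noise rate. These conjectures were previously known for $-1/2\leq\rho\leq2/5$, and in the limit $\rho\to1$, where they become the Gaussian double bubble theorem. The proof decomposes the Gaussian kernel into random triangles that calibrate the triple junction, and it combines this calibration with a Poincar\'e inequality for measurable partitions.
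\end{abstract}
\maketitle

\section{Introduction}

Milman and Neeman \cite{MN22} showed that the cones over a regular simplex have the least Gaussian surface area among partitions of $\R^n$ into $m\leq n+1$ sets of given Gaussian measures. Surface area is the first order term of a nonlocal quantity, noise stability, as the correlation $\rho$ tends to $1$. Applications require noise stability at a fixed $\rho$. With this in mind, Heilman \cite{Hei19} studied a stable form of the surface area inequality, and derived from it a noise stability bound for $\rho$ near $1$. That bound has an error term $o(\sqrt{1-\rho^2})$ which depends on the competing sets, so it does not identify the optimal sets for any fixed $\rho$. Here we identify them, for three sets of equal measure and all $\rho$ close to $1$.

The main application is to voting. Suppose many voters choose independently and uniformly among $m$ candidates, and each ballot is then replaced by a random one with probability $1-\rho$. Consider voting methods that give the candidates equal chances and give each voter little influence. The Plurality is Stablest Conjecture \cite{KKMO07,IM12} predicts that, among such methods, plurality is asymptotically the most likely to keep its winner. The case $m=2$ is the Majority is Stablest Theorem \cite{MOO10}. We obtain the case $m=3$ when ballots are rarely corrupted.

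\subsection{Noise Stability}

Let $\gamma_n(x):=(2\pi)^{-n/2}e^{-\|x\|^2/2}$ for $x\in\R^n$. We also write $\gamma_n$ for the measure with this density. Let $X,Z$ be independent with law $\gamma_n$. For $0<\rho<1$, put
$$Y:=\rho X+\sqrt{1-\rho^2}\,Z,\qquad T_\rho u(x):=\E\, u(\rho x+\sqrt{1-\rho^2}\,Z).$$
The \textbf{noise stability} of a measurable set $\Omega\subseteq\R^n$ is $\P(X\in\Omega,\,Y\in\Omega)$.

\begin{prob}[\textbf{Standard Simplex Problem, Equal Measures}]\label{prob}
Fix $m\geq3$ and $0<\rho<1$. Maximize
$$\sum_{i=1}^m\P(X\in\Omega_i,\,Y\in\Omega_i)$$
over all measurable partitions $\Omega_1,\ldots,\Omega_m$ of $\R^n$ with $\gamma_n(\Omega_i)=1/m$ for every $i$.
\end{prob}

For $n\geq m-1$, let $z_1,\ldots,z_m\in\R^n$ be unit vectors with pairwise inner products $-1/(m-1)$, and let
\begin{equation}\label{Adef}
A_i:=\{x\in\R^n\colon\langle x,z_i\rangle\geq\langle x,z_j\rangle\text{ for all }j\}.
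\end{equation}
When $m=3$, these sets are three planar $120$ degree sectors, multiplied by $\R^{n-2}$.

\begin{conj}[\textbf{Standard Simplex Conjecture} \cite{IM12}]\label{conj}
If $n\geq m-1$, then $A_1,\ldots,A_m$ maximize Problem \ref{prob}.
\end{conj}

For $m=3$, Heilman \cite{Hei14} proved Conjecture \ref{conj} when $\rho$ is small in terms of $n$. Heilman and Tarter \cite{HT21} removed the dependence on $n$ by showing that maximizers are $(m-1)$-dimensional. The range was enlarged to $\rho<1/10$ in \cite{Hei23} and to $\rho\leq2/5$ in \cite{Hei26}. The latter paper also treats the negative correlations $-1/2\leq\rho<0$. We know of no earlier proof of a case with $2/5<\rho<1$.

The limit $\rho\to1$ with $m=3$ is the Gaussian double bubble theorem \cite{CCH08,MN22}. The statement for $\rho$ near $1$ is not a formal consequence of this limit. For unequal measures, translates of the sets \eqref{Adef} minimize surface area, and yet they maximize noise stability for no $\rho\in(0,1)$ \cite{HMN16}. Moreover, at distance about $\sqrt{1-\rho}$ from the triple junction the problem remains fully nonlocal, however close $\rho$ is to $1$.

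\begin{theorem}[\textbf{Main Theorem}]\label{main}
There is an absolute constant $\rho_0<1$ such that the following holds for all $\rho\in(\rho_0,1)$ and $n\geq2$. If $\Omega_1,\Omega_2,\Omega_3$ is a measurable partition of $\R^n$ into sets of Gaussian measure $1/3$, then
$$\sum_{i=1}^3\P(X\in\Omega_i,\,Y\in\Omega_i)\leq\sum_{i=1}^3\P(X\in A_i,\,Y\in A_i).$$
Equality holds if and only if there is an orthogonal map $O$ such that $\Omega_i=OA_i$ for all $i$, up to sets of measure zero.
\end{theorem}

We deduce Theorem \ref{main} from \cite{HT21} and the following quantitative statement.

\begin{theorem}[\textbf{Stable Version in the Plane}]\label{planar}
There are absolute constants $\rho_0<1$ and $c>0$ such that, for all $\rho\in(\rho_0,1)$ and every measurable partition $\Omega_1,\Omega_2,\Omega_3$ of $\R^2$ into sets of Gaussian measure $1/3$,
$$\sum_{i=1}^3\big[\P(X,Y\in A_i)-\P(X,Y\in\Omega_i)\big]\geq c\sqrt{1-\rho^2}\,\min_{O\in O(2)}\Big(\sum_{i=1}^3\gamma_2(\Omega_i\setminus OA_i)\Big)^2.$$
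\end{theorem}

\begin{remark}
The proof uses compactness and gives no numerical value of $\rho_0$. It does not settle Conjecture \ref{conj} for $2/5<\rho\leq\rho_0$, or for $m\geq4$.
\end{remark}

\subsection{Plurality is Stablest}

Let $\Delta_3\subseteq\R^3$ be the set of probability vectors. Let $u$ be uniform in $\{1,2,3\}^n$, and form $u'$ by resampling each coordinate of $u$ independently with probability $1-\rho$. For $F=(F_1,F_2,F_3)\colon\{1,2,3\}^n\to\Delta_3$, define
$$S_\rho F:=\E\langle F(u),F(u')\rangle,\qquad\operatorname{Inf}_i(F_j):=\E\operatorname{Var}_{u_i}F_j(u).$$
Let $\mathrm{PLUR}_n(u)\in\Delta_3$ be the uniform distribution on the candidates with the most votes in $u$.

\begin{cor}[\textbf{Plurality is Stablest, Three Candidates, Small Noise}]\label{plur}
For every $\rho\in(\rho_0,1)$ and $\delta>0$ there is $\tau>0$ with the following property. If $F\colon\{1,2,3\}^n\to\Delta_3$ satisfies $\E F=(1/3,1/3,1/3)$ and $\operatorname{Inf}_i(F_j)\leq\tau$ for all $i,j$, then
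$$S_\rho F\leq\lim_{N\to\infty}S_\rho\mathrm{PLUR}_N+\delta.$$
\end{cor}

\subsection{Method and Organization}

We compare a partition of the plane with the sectors using two quantities. The first, $\cD$, is a weighted measure of the set where the two partitions disagree. The second, $\cR$, counts pairs of nearby points whose labels are in an order that no translate of the sectors allows. For orientation, suppose each of the three rays is displaced normally by a small smooth function $F$. Then $\cD\approx\frac12\int F^2\gamma_2$ and $\cR\approx\frac12\int(F')^2\gamma_2$, with the integrals taken over the rays. We show that the normalized loss of noise stability is at least $\frac34\cR-\cD$, and that $\cD\leq\frac23\cR$. Both statements hold up to errors which are small \emph{relative to} $\cR+\cD$. This is why the conclusion is exact.

\begin{itemize}
\item Section \ref{secpre} contains notation and the results we quote.
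\item Section \ref{seccomp} shows that a competitor is close to the sectors. It uses the subadditivity of rotation sensitivity from \cite{KKO18}.
\item Section \ref{sectrunc} relabels points that are far from the sector of their label.
\item Section \ref{seccal} proves the bound $\frac34\cR-\cD$. This is a nonlocal counterpart of the paired calibrations of Lawlor and Morgan \cite{LM94}. Sign kernels were used to calibrate a single set in \cite{Cab20,Pag20}. The count on a triangle is related to the count of non-monochromatic simplices by Mirzakhani and Vondr\'ak \cite{MV15}.
\item Section \ref{secpoin} proves the bound $\cD\leq\frac23\cR$. It uses the path method of \cite{DS91}, with long jumps cut into equal short ones as in \cite{EO15}.
\item Section \ref{secmain} proves Theorems \ref{main} and \ref{planar} and Corollary \ref{plur}.
\end{itemize}

\section{Preliminaries and Notation}\label{secpre}

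\subsection{Quoted Results}

\begin{theorem}[\textbf{Borell's Inequality} \cite{Bor85}]\label{borell}
Let $0<\rho<1$. If $S\subseteq\R^n$ is measurable and $H$ is a half space with $\gamma_n(H)=\gamma_n(S)$, then $\P(X\in S,\,Y\notin S)\geq\P(X\in H,\,Y\notin H)$.
\end{theorem}

\begin{theorem}[\textbf{Dimension Reduction} {\cite[Theorem 1.9 and Lemma 2.3]{HT21}}]\label{dimred}
Let $m=3$, $n\geq2$ and $0<\rho<1$. Problem \ref{prob} has a maximizer. After a rotation and changes of measure zero, every maximizer has the form $\Omega_i=\Omega_i'\times\R^{n-2}$ with $\Omega_i'\subseteq\R^2$.
\end{theorem}

For $\Omega\subseteq\R^2$, let $P_\gamma(\Omega)$ be the integral of $\gamma_2$ over the reduced boundary of $\Omega$. We set $P_\gamma(\Omega)=\infty$ if $\Omega$ does not have locally finite perimeter.

\begin{theorem}[\textbf{Gaussian Double Bubble} {\cite[Theorems 1.1 and 1.2]{MN22}}]\label{bubble}
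If $\Omega_1,\Omega_2,\Omega_3$ partition $\R^2$ into sets of Gaussian measure $1/3$, then $\frac12\sum_iP_\gamma(\Omega_i)\geq3/(2\sqrt{2\pi})$. Equality holds only if $\Omega_i=OA_i$ for all $i$, up to measure zero, for some $O\in O(2)$.
\end{theorem}

\subsection{Notation}

Until the end of the proof of Theorem \ref{planar} we work in $\R^2$ with $m=3$, and we write $\gamma:=\gamma_2$. The area of $S$ is $|S|$, and $B(R)$ is the closed disc of radius $R$ about $0$. The letters $C,c$ denote positive absolute constants that may change from line to line. We set
$$\epsilon:=\sqrt{1-\rho^2},\qquad k_\epsilon(v):=\epsilon^{-2}\gamma(v/\epsilon),$$
and we always assume that $\epsilon$ is smaller than a suitable absolute constant. The density of $(X,Y)$ is
\begin{equation}\label{Kdef}
K(x,y):=\frac1{2\pi}\,k_\epsilon(y-x)\,e^{-\langle x,y\rangle/(1+\rho)}.
\end{equation}

A \textbf{partition} is a Borel map $f\colon\R^2\to\{1,2,3\}$, and $f(x)$ is the \textbf{label} of $x$. We call $f$ \textbf{balanced} if $\gamma(\{f=i\})=1/3$ for all $i$. Let $f_*$ be a partition with $x\in A_{f_*(x)}$ for all $x$. Problem \ref{prob} asks for the minimum, over balanced $f$, of
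$$\cE(f):=\P(f(X)\neq f(Y)).$$

\begin{definition}[\textbf{Depth and Flux}]
For a partition $f$, let $M_f:=\{f\neq f_*\}$, and define
\begin{gather*}
d_f(x):=\langle x,z_{f_*(x)}-z_{f(x)}\rangle/\sqrt3\geq0,\qquad\cD(f):=\int d_f\,d\gamma,\\
\mu_{ij}(f):=\gamma(A_i\cap\{f=j\})-\gamma(A_j\cap\{f=i\}).
\end{gather*}
\end{definition}

\begin{definition}[\textbf{Reversed Pairs}]
A pair $(x,y)$ is \textbf{reversed} for $f$ if $\langle y-x,z_{f(y)}-z_{f(x)}\rangle<0$. Let $\rev_f(x,y)$ be the indicator of this event, and define
$$\cR(f):=\frac{\sqrt{2\pi}}{\epsilon}\iint K(x,y)\rev_f(x,y)\,dx\,dy.$$
\end{definition}

The function $\rev_f$ is symmetric, and $\rev_{f_*}=0$. If $x_0,\ldots,x_N$ are distinct points that lie on a line in this order, then
\begin{equation}\label{subadd}
\rev_f(x_0,x_N)\leq\sum_{j=0}^{N-1}\rev_f(x_j,x_{j+1}).
\end{equation}
Indeed, if the right side is zero, then $\langle x_N-x_0,z_{f(x_j)}\rangle$ is nondecreasing in $j$.

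Whenever $i\neq j$ are labels, $l$ denotes the third label. The \textbf{$(i,j)$-coordinates} of $x$ are the orthonormal coordinates
$$r:=-\langle x,z_l\rangle,\qquad t:=\langle x,z_i-z_j\rangle/\sqrt3.$$
In them, $z_i=(\frac12,\frac{\sqrt3}2)$, $z_j=(\frac12,-\frac{\sqrt3}2)$ and $z_l=(-1,0)$. The ray $A_i\cap A_j$ is $\{r\geq0,\,t=0\}$. On $\{r>0\}$ we have $f_*=i$ if $t>0$ and $f_*=j$ if $t<0$. Also $A_l\subseteq\{r\leq0\}$ and $A_j\subseteq\{t\leq0\}$. From the definition of $d_f$,
\begin{align}
x\in A_i,\ f(x)=j\quad&\Longrightarrow\quad d_f(x)=t\ \text{ and }\ r\geq-t,\label{depth1}\\
r>0,\ f(x)=l\quad&\Longrightarrow\quad d_f(x)\geq\sqrt3\,r/2.\label{depth2}
\end{align}

Let $\cL$ be the union of the three lines $\R z_l$. By \eqref{depth1}, every $x\in M_f$ is within distance $d_f(x)$ of $\cL$. The $u$-neighborhood of $\cL$ has Gaussian measure at most $Cu$, and its intersection with $B(R)$ has area at most $CRu$. So, for measurable $S\subseteq M_f$,
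\begin{equation}\label{bathtub}
\gamma(S)^2\leq C\int_Sd_f\,d\gamma,\qquad|S\cap B(R)|^2\leq CR\int_{S\cap B(R)}d_f\,dx.
\end{equation}

\section{Compactness}\label{seccomp}

Let $X_\theta:=X\cos\theta+Z\sin\theta$ and $E_\theta(f):=\P(f(X_0)\neq f(X_\theta))$, so that $\cE=E_{\arccos\rho}$. The process $(X_\theta)$ is stationary. Almost surely it traces an ellipse about the origin, which meets each ray $A_i\cap A_j$ once per period. Hence $E_\theta(f_*)\leq3\theta/(2\pi)$, and
\begin{equation}\label{sector}
\limsup_{\rho\to1}\cE(f_*)/\epsilon\leq3/(2\pi).
\end{equation}

\begin{lemma}[\textbf{Convergence to the Sectors}]\label{compact}
Let $\rho_k\to1$, and let $f_k$ be balanced partitions with $\limsup_k\cE(f_k)/\epsilon\leq3/(2\pi)$, where $\cE$ and $\epsilon$ are taken at $\rho_k$. Along a subsequence there are $O_k\in O(2)$ such that
$$\gamma(M_{f_k\circ O_k})\to0,\qquad\mu_{ij}(f_k\circ O_k)=0\quad\text{for all }i,j.$$
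\end{lemma}

\begin{proof}
By stationarity and the union bound, $E_{N\theta}\leq NE_\theta$ for integers $N\geq1$. By the Hermite expansion, $E_\theta$ is nondecreasing in $\theta\in[0,\pi/2]$. Fix $\theta\in(0,\pi/2)$ and take $N=\lceil\theta/\arccos\rho_k\rceil$. We get
\begin{equation}\label{macro}
\limsup_kE_\theta(f_k)\leq3\theta/(2\pi).
\end{equation}
If $u=1_{\{f_k=i\}}$, then in $L^2(\gamma)$ we have $\|u-T_{\cos\theta}u\|^2\leq\langle u,u-T_{\cos\theta}u\rangle\leq E_\theta(f_k)$. The operator $T_{\cos\theta}$ is compact and $\theta$ is arbitrary, so these indicators form a precompact set. Pass to a subsequence that converges in measure to a partition $f$. Then $f$ is balanced, and $E_\theta(f)\leq3\theta/(2\pi)$ by \eqref{macro}.

Let $u_i:=1_{\{f=i\}}$ and $0<s<1$. If $(X'_\theta)$ is an independent copy of $(X_\theta)$, then $(sX_\theta+\sqrt{1-s^2}X_\theta')$ has the law of $(X_\theta)$. So Jensen's inequality gives
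$$\frac12\sum_i\E|T_su_i(X_\theta)-T_su_i(X_0)|\leq\frac12\sum_i\E|u_i(X_\theta)-u_i(X_0)|=E_\theta(f)\leq\frac{3\theta}{2\pi}.$$
Divide by $\theta$ and let $\theta\to0$. By Fatou's lemma, $\frac12\sqrt{2/\pi}\sum_i\int\|\nabla T_su_i\|\,d\gamma\leq3/(2\pi)$. Now let $s\to1$. Lower semicontinuity of the weighted total variation gives $\frac12\sum_iP_\gamma(\{f=i\})\leq3/(2\sqrt{2\pi})$. By Theorem \ref{bubble}, after composing every $f_k$ with one orthogonal map, we have $\gamma(M_{f_k})\to0$.

Let $O_\alpha$ be the rotation by $\alpha$, with the orientation chosen so that $\mu_{12}(f_*\circ O_\alpha)=\alpha/(2\pi)$ for $|\alpha|\leq1$. The function $\alpha\mapsto\mu_{12}(f_k\circ O_\alpha)$ is continuous, and on $[-1,1]$ it differs from $\alpha/(2\pi)$ by at most $\gamma(M_{f_k})$. So, for large $k$, it has a zero with $|\alpha|\leq2\pi\gamma(M_{f_k})$. We use this rotation. Every balanced partition satisfies $\sum_j\mu_{ij}=0$ for all $i$, that is, $\mu_{12}=\mu_{23}=\mu_{31}$. So all of the fluxes vanish.
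\end{proof}

\section{Truncation}\label{sectrunc}

The next lemma reduces us to partitions of bounded depth. The new partition need not be balanced.

\begin{lemma}[\textbf{Truncation}]\label{trunc}
Let $f$ be a partition with $\gamma(M_f)$ smaller than a suitable absolute constant. There is a partition $g$ with $d_g\leq16$ and $\{g\neq f\}\subseteq M_f$ such that
$$\cE(g)+\epsilon\,\gamma(\{g\neq f\})\leq\cE(f)+C\epsilon\,\gamma(\{d_g\geq1\}).$$
\end{lemma}

\begin{proof}
For each $l$, let $(r_l,t_l)$ be the $(i,j)$-coordinates, where $i<j$ are the other labels. Choose $u\in[1,2]$ and labels $\sigma_l\neq l$ uniformly and independently. Divide the plane into seven regions: the triangle $H_0:=\{\max_lr_l\leq4u\}$, the three half strips $H_l:=\{r_l>4u,\ |t_l|\leq u\}$, and the three sets $A_i\setminus(H_0\cup\cdots\cup H_3)$. On $H_0$, let $g=f$. On $H_l$, obtain $g$ from $f$ by replacing the label $l$ with $\sigma_l$. Elsewhere, let $g=f_*$.

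We have $d_g\leq\|x\|\leq16$ on $H_0$ and $d_g\leq2$ on the half strips. Let $S:=\{g\neq f\}$, which depends on $u$ but not on $\sigma$, and let $G:=\{d_f\geq1\}$. We claim that $S\subseteq G$. On the half strips this follows from \eqref{depth2}. On the last three regions it follows from \eqref{depth1}, since a point with $|t_l|<1$ and $r_l\geq-1$ belongs to $H_0\cup H_l$.

If $x,y$ belong to the same region, then checking the three kinds of region gives
\begin{equation}\label{same}
\P_\sigma(g(x)\neq g(y))+\tfrac12|1_S(x)-1_S(y)|\leq1_{\{f(x)\neq f(y)\}}.
\end{equation}
For arbitrary $x,y$, \eqref{same} holds after adding $\frac32(1_G(x)+1_G(y))$ to its right side.

If $x,y$ are in different regions, then $u$ lies between $\xi(x)$ and $\xi(y)$ for one of the nine linear functions $\xi\in\{r_l/4,\pm t_l\}$. For a given $\xi$, the probability of this over $u$ is $|\phi(\xi(x))-\phi(\xi(y))|$, where $\phi$ is the nearest point projection onto $[1,2]$. Since $|\phi(\rho s)-\phi(s)|\leq2(1-\rho)/\rho$ for all $s\in\R$, we have $\E|\phi(\xi(x))-\phi(\xi(\rho x+\epsilon Z))|\leq C\epsilon$ for every $x$. We now average over $(X,Y)$, $u$ and $\sigma$. For some choice of $u$ and $\sigma$,
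\begin{equation}\label{avg}
\cE(g)+\P(X\in S,\,Y\notin S)\leq\cE(f)+C\epsilon\gamma(G)\leq\cE(f)+C\epsilon\gamma(S)+C\epsilon\gamma(\{d_g\geq1\}).
\end{equation}

If $\gamma(S)=0$ we are done. Otherwise define $b>0$ by $\gamma_1((b,\infty))=\gamma(S)$. The interval $(b,b+\epsilon]$ has Gaussian measure at least $(1-e^{-b\epsilon})\gamma(S)$. Given that the first coordinate of $X$ is in this interval, the first coordinate of $Y$ is at most $b$ with probability at least $c$. By Theorem \ref{borell},
$$\P(X\in S,\,Y\notin S)\geq c\min(b,1/\epsilon)\,\epsilon\gamma(S).$$
Both $b$ and $1/\epsilon$ are as large as we wish, so the lemma follows from \eqref{avg}.
\end{proof}

\section{Calibration by Triangles}\label{seccal}

For labels $i,j$ and $v\in\R^2$, let $s_{ij}(v):=\sign\langle v,z_j-z_i\rangle$, so that $s_{ii}=0$ and $s_{ij}(v)=-s_{ji}(v)=s_{ji}(-v)$. For a symmetric integrable kernel $V$, define
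$$\cB_V(g):=\iint V(x,y)\,s_{g(x)g(y)}(y-x)\,dx\,dy.$$
For almost every pair, $1_{\{g(x)\neq g(y)\}}=s_{g(x)g(y)}(y-x)+2\rev_g(x,y)$. Therefore
\begin{equation}\label{split}
\cE(g)=\cB_K(g)+\epsilon\sqrt{2/\pi}\,\cR(g).
\end{equation}
With two labels, $\cB_K$ would be linear in the indicator functions of the sets. With three labels it has a quadratic part. We control that part by grouping pairs into triangles.

\subsection{Random Triangles}

\begin{lemma}[\textbf{Exchangeable Extension}]\label{exch}
There is an exchangeable random vector $(\lambda_1,\lambda_2,\lambda_3)\in(0,\infty)^3$ such that $(\lambda_1,\lambda_2)$ has density proportional to $e^{-(\alpha^2+\alpha\beta+\beta^2)/2}$ at $(\alpha,\beta)\in(0,\infty)^2$.
\end{lemma}

\begin{proof}
For $L,b>0$, let $\nu_{L,b}$ be $1/\sqrt3$ times the area measure on
$$\{\lambda\in(0,b)^3\colon\lambda_1+\lambda_2+\lambda_3\in\{L,L-b,L-2b,\ldots\}\}.$$
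This measure is invariant under permutations of the coordinates. Its marginal on the first two coordinates has density $1_{\{\sigma<L,\ h<b\}}$, where $\sigma:=\alpha+\beta$ and $h:=\max(\alpha,\beta)$.

We have $h\leq\sigma\leq2h$, and the desired density is $P(\sigma,h):=e^{-(\sigma^2-\sigma h+h^2)/2}$. For $b\leq L\leq2b$,
$$-\partial_1P(b,b)=\tfrac b2P(b,b)\geq0,\qquad\partial_1\partial_2P(L,b)=\big[\tfrac12+(L-\tfrac b2)(b-\tfrac L2)\big]P(L,b)\geq0.$$
Consider the nonnegative symmetric measure
$$\int_0^\infty(-\partial_1P(b,b))\,\nu_{b,b}\,db+\int_0^\infty\int_b^{2b}\partial_1\partial_2P(L,b)\,\nu_{L,b}\,dL\,db.$$
Since $\partial_2P(2b,b)=0$, its marginal density is
\begin{align*}
&-\int_\sigma^\infty\partial_1P(b,b)\,db+\int_h^\infty\int_{\max(\sigma,b)}^{2b}\partial_1\partial_2P(L,b)\,dL\,db\\
&\qquad=-\int_\sigma^\infty(\partial_1P+\partial_2P)(b,b)\,db-\int_h^\sigma\partial_2P(\sigma,b)\,db=P(\sigma,h).
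\end{align*}
So the measure is finite, and we normalize it.
\end{proof}

For $i\neq j$, let $\Gamma_{ij}:=\{\alpha z_i-\beta z_j\colon\alpha,\beta>0\}$. These six cones partition the plane up to measure zero, and
\begin{equation}\label{order}
\langle v,z_i\rangle>\langle v,z_l\rangle>\langle v,z_j\rangle,\qquad\forall\,v\in\Gamma_{ij}.
\end{equation}
For $a\in\R^2$, consider the random triangle with vertices
$$x_i:=a-\epsilon\lambda_iz_i,\qquad i=1,2,3.$$
Its vertices lie on the three boundary rays of the sectors translated to $a$. Since $\|\alpha z_i-\beta z_j\|^2=\alpha^2+\alpha\beta+\beta^2$, the edge $x_j-x_i$ has density $6k_\epsilon1_{\Gamma_{ij}}$.

For $p=(p_1,p_2,p_3)\in\{1,2,3\}^3$, let $\sgn(p)$ be the sign of $p$ if $p$ is a permutation, and $0$ otherwise.

\begin{lemma}[\textbf{Triangle Identity}]\label{tri}
For every $p\in\{1,2,3\}^3$,
$$\sum_{i<j}s_{p_ip_j}(x_j-x_i)=2-2\,\#\{i\colon p_i=i\}+\sgn(p).$$
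If $\sgn(p)=-1$, then two of the terms on the left equal $-1$.
\end{lemma}

\begin{proof}
The term of $\{i,j\}$ is $0$ if $p_i=p_j$. If $p_i\neq p_j$, then by \eqref{order} it is $-1$ when $p_i=i$ or $p_j=j$, and it is $1$ otherwise. If $p$ is constant, both sides vanish.

Suppose $p$ takes two values, say $p_1\neq p_2=p_3$. There are two nonzero terms. If $p_1=1$, both are negative and $p$ has two fixed points. If $p_1\neq1$, the term of $\{1,j\}$ is negative exactly when $p_j=j$. The identity holds in both cases.

Finally, the identity permutation, a transposition and a $3$-cycle have three, two and zero negative terms. Both sides are then $-3$, $-1$ and $3$, respectively.
\end{proof}

If $y-x=\alpha z_i-\beta z_j\in\Gamma_{ij}$, put $a(x,y):=x+\alpha z_i=y+\beta z_j$. Thus $a(x_i,x_j)=a$. The function $a(x,y)$ is symmetric, and it commutes with the reflections that permute $z_1,z_2,z_3$. The vector $a(x,x+v)-x$ depends only on $v$, and its norm is at most $\|v\|$.

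Fix a smooth radial function $\chi\colon\R^2\to[0,1]$ with compact support and $\chi=1$ on $B(200)$. Define
$$\omega(a):=\frac{\chi(a)}{2\pi}e^{-\|a\|^2/(1+\rho)},\qquad W(x,y):=\omega(a(x,y))\,k_\epsilon(y-x).$$
Near the origin $W$ is close to $K$, and $W$ is exactly a superposition of triangles. Indeed, splitting according to the cone that contains $y-x$, we find for bounded symmetric $\varphi$ that
\begin{equation}\label{super}
\iint W(x,y)\varphi(x,y)\,dx\,dy=\frac13\,\E\int\omega(a)\sum_{i<j}\varphi(x_i,x_j)\,da.
\end{equation}
Define
$$\cT(g):=\frac13\,\E\int\omega(a)\sgn(g(x_1),g(x_2),g(x_3))\,da.$$
If $a$ is interior to $A_i$, then so are $x_j$ and $x_l$, since $-z_j,-z_l\in A_i$. This observation, the last assertion of Lemma \ref{tri}, and \eqref{super} give
\begin{equation}\label{Tbound}
\cT(f_*)=0,\qquad\cT(g)\geq-\frac12\iint W\rev_g.
\end{equation}

\subsection{Expansion About the Sectors}

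Fix a partition $g$ and a symmetric integrable kernel $V$. For $i\neq j$, put $\kappa_{ij}:=s_{ij}+s_{jl}+s_{li}$, and define
\begin{gather*}
J_{ij}^V(x):=\int_{A_l}V(x,y)\kappa_{ij}(y-x)\,dy,\qquad\cJ_V:=2\sum_{i\neq j}\int_{A_i\cap\{g=j\}}J^V_{ij}(x)\,dx,\\
q(x,y):=\big(s_{g(x)g(y)}-s_{g(x)f_*(y)}-s_{f_*(x)g(y)}+s_{f_*(x)f_*(y)}\big)(y-x),\qquad\cQ_V:=\iint Vq.
\end{gather*}

\begin{lemma}[\textbf{Exact Expansion}]\label{expand}
For every partition $g$,
$$\cB_K(g)-\cB_K(f_*)=2\iint K(x,y)\,s_{g(x)f_*(x)}(y-x)\,dx\,dy+\cT(g)+\cJ_{K-W}+\cQ_{K-W}.$$
\end{lemma}

\begin{proof}
For $i\neq j$ and any label $p$, we have $s_{jp}-s_{ip}=s_{ji}+1_{\{p=l\}}\kappa_{ij}$. Using this and the symmetry of $V$,
\begin{equation}\label{general}
\cB_V(g)-\cB_V(f_*)=2\iint V(x,y)\,s_{g(x)f_*(x)}(y-x)\,dx\,dy+\cJ_V+\cQ_V.
\end{equation}
So it suffices to show that $\cT(g)=\cJ_W+\cQ_W$.

Let $\omega_i(x):=\E\,\omega(x+\epsilon\lambda_iz_i)$. By Lemma \ref{tri}, \eqref{super} and $\cT(f_*)=0$,
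\begin{equation}\label{BW}
\cB_W(g)-\cB_W(f_*)=\frac23\int\big(\omega_{f_*(x)}(x)-\omega_{g(x)}(x)\big)\,dx+\cT(g).
\end{equation}
For all $i\neq j$ we have $\int_{x+\Gamma_{ij}}W(x,y)\,dy=\omega_i(x)/6$. By \eqref{order}, $s_{ji}$ equals $1$ on $\Gamma_{ij},\Gamma_{il},\Gamma_{lj}$ and $-1$ on $\Gamma_{ji},\Gamma_{jl},\Gamma_{li}$. Hence
$$2\int W(x,y)s_{ji}(y-x)\,dy=\tfrac23(\omega_i(x)-\omega_j(x)).$$
Comparing \eqref{BW} with \eqref{general} for $V=W$ completes the proof.
\end{proof}

The last two terms in Lemma \ref{expand} are negligible except near the junction and at points far from the rays. To express this, let $c_0>0$ be a sufficiently small absolute constant, and put
$$\vartheta(x):=1_{\{d_g(x)\geq\|x\|/10\}}+e^{-c_0\|x\|^2/\epsilon^2}.$$

\begin{lemma}[\textbf{Error Terms}]\label{error}
If $d_g\leq16$, then $|\cJ_{K-W}|+|\cQ_{K-W}|\leq C\epsilon\int\vartheta\,d_g\,dx$.
\end{lemma}

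\begin{proof}
Let $V:=K-W$ and $G(x):=(2\pi)^{-1}e^{-\|x\|^2/(1+\rho)}$. By \eqref{Kdef},
$$V(x,x+v)=k_\epsilon(v)\Big[e^{\|v\|^2/(4+4\rho)}G(x+v/2)-\omega(a(x,x+v))\Big].$$
We claim that, whenever $\|x\|\leq199$ or $\|v\|\geq1$,
\begin{equation}\label{Vbound}
|V(x,x+v)|\leq C\epsilon(\|x\|+\epsilon)k_{2\epsilon}(v),\qquad\|\nabla_x[V(x,x+v)]\|\leq C\epsilon\,k_{2\epsilon}(v).
\end{equation}
It is enough to bound the bracket by $C\|v\|(\|x\|+\|v\|)e^{\|v\|^2}$ and its gradient by $C\|v\|e^{\|v\|^2}$. If $\|v\|\geq1$, this holds because $G$, $\omega$ and their gradients are bounded. If $\|v\|<1$ and $\|x\|\leq199$, we may replace $\omega$ by $G$. We then use that $\nabla G$ is bounded and Lipschitz, and that it vanishes at $0$.

\emph{The term $\cJ_V$.} Let $x\in A_i$ and $g(x)=j\neq i$. Write $x=(r,t)$ in $(i,j)$-coordinates, so $t=d_g(x)\leq16$. Let $J:=J_{ij}^V$. We show that $|J(x)|\leq C\epsilon t\,\vartheta(x)$.

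If $\epsilon\leq\|x\|\leq10t$, then $\|x\|\leq160$, and \eqref{Vbound} gives $|J(x)|\leq C\epsilon\|x\|\leq C\epsilon t$.

In the other cases we compare $x$ with $x':=(r,0)$. The reflection in $\{t=0\}$ fixes $x'$, preserves $A_l$ and $V$, and changes the sign of $\kappa_{ij}$. So
\begin{equation}\label{odd}
J(x')=0.
\end{equation}
Consequently,
\begin{align*}
|J(x)|\leq{}&3\int|V(x,x+v)-V(x',x'+v)|\,1_{A_l}(x+v)\,dv\\
&+3\int|V(x',x'+v)|\,|1_{A_l}(x+v)-1_{A_l}(x'+v)|\,dv.
\end{align*}
In the second integral, $x'+v$ is within distance $t$ of $\cL$. The integral of $k_{2\epsilon}$ or $k_{3\epsilon}$ over such $v$ is at most $Ct/\epsilon$. If $\|x\|<\epsilon$, then \eqref{Vbound} bounds both integrals by $C\epsilon t$.

It remains to treat $\|x\|>10t$. Then $r\geq\|x\|/2$ by \eqref{depth1}. Since $A_l\subseteq\{r\leq0\}$, both integrands vanish unless $\|v\|\geq\|x\|/2$. For such $v$, \eqref{Vbound} applies on the whole segment from $x'$ to $x$, and $k_{2\epsilon}(v)\leq Ce^{-c\|x\|^2/\epsilon^2}k_{3\epsilon}(v)$. Therefore
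$$|J(x)|\leq C(\|x\|+\epsilon)\,t\,e^{-c\|x\|^2/\epsilon^2}\leq C\epsilon t\,\vartheta(x).$$

\emph{The term $\cQ_V$.} Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. The number $q(x,y)$ is the value of the antisymmetric form $(s_{ij}(y-x))_{i,j}$ on the vectors $e_{g(x)}-e_{f_*(x)}$ and $e_{g(y)}-e_{f_*(y)}$. So $q(x,y)=0$ unless $x,y\in M_g$ and $\{g(x),f_*(x)\}\neq\{g(y),f_*(y)\}$. Also $|q|\leq4$. By symmetry, we need only consider such pairs with $d_g(y)\leq d_g(x)=:t$.

By \eqref{depth1}, $x$ and $y$ are within distance $t$ of two different lines of $\cL$. These lines meet at $60$ degrees, so $\|x\|\leq2(t+\|v\|)$, where $v:=y-x$. In particular \eqref{Vbound} applies. Moreover $\|v\|\geq\frac25\|x\|$ if $\|x\|>10t$. It follows that
$$|V(x,y)|\leq C\epsilon(t+\epsilon)\,\vartheta(x)\,k_{4\epsilon}(v).$$
The integral of $k_{4\epsilon}(y-x)$ over all $y$ within distance $t$ of $\cL$ is at most $C\min(1,t/\epsilon)$. Since $(t+\epsilon)\min(1,t/\epsilon)\leq2t$, integrating over $x$ completes the proof.
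\end{proof}

\begin{lemma}[\textbf{Calibration Inequality}]\label{calib}
If $d_g\leq16$, then
$$\frac{\cE(g)-\cE(f_*)}{\epsilon\sqrt{2/\pi}}\geq\Big(\frac34-C\sqrt\epsilon\Big)\cR(g)-(1+C\epsilon)\cD(g)-C\int\vartheta\,d_g\,dx.$$
\end{lemma}

\begin{proof}
We use \eqref{split}, $\cR(f_*)=0$, and Lemmas \ref{expand} and \ref{error}. Two terms remain to be estimated.

Let $\zeta$ be a standard real Gaussian. For $x\in M_g$, the conditional mean of $s_{g(x)f_*(x)}(Y-x)$ given $X=x$ is
$$\E\sign\big(\epsilon\zeta-(1-\rho)d_g(x)\big)=-\P\Big(|\zeta|\leq\frac{\epsilon\,d_g(x)}{1+\rho}\Big)\geq-\sqrt{\frac2\pi}\,\frac{\epsilon\,d_g(x)}{1+\rho}.$$
So the first term in Lemma \ref{expand} is at least $-(1+C\epsilon)\epsilon\sqrt{2/\pi}\,\cD(g)$.

For $\cT(g)$ we use \eqref{Tbound}. Where $W\neq0$, we have $\|x\|,\|y\|\leq C+\|y-x\|$. Hence $W\leq(1+C\sqrt\epsilon)K$ if $\|y-x\|\leq\sqrt\epsilon$, and $W\leq\epsilon^2\gamma(x)\gamma(y)$ otherwise.

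Suppose $(x,y)$ is reversed, with $g(x)=j$, $g(y)=i$ and $d_g(y)\leq d_g(x)$. In $(i,j)$-coordinates, $-d_g(y)\leq t(y)<t(x)\leq d_g(x)$. So $y$ is within distance $d_g(x)$ of $\cL$. By symmetry, $\iint\rev_g\,d\gamma\,d\gamma\leq C\cD(g)$. Altogether,
$$\cT(g)\geq-\Big(\frac14+C\sqrt\epsilon\Big)\epsilon\sqrt{2/\pi}\,\cR(g)-C\epsilon^2\cD(g),$$
and the lemma follows.
\end{proof}

\section{A Poincar\'e Inequality for Partitions}\label{secpoin}

\subsection{Long Pairs}

The quantity $\cR$ mostly involves pairs at distance about $\epsilon$. We first show that it controls reversed pairs at a fixed distance, with an explicit constant.

\begin{lemma}[\textbf{Path Lemma}]\label{path}
Let $\Psi\colon\R^2\times\R^2\to[0,\infty)$ be upper semicontinuous, with compact support disjoint from the diagonal. Suppose that, for all $p\in\R^2$ and all unit vectors $e$,
$$\widehat\Psi(p,e):=\int_0^\infty\int_0^\infty(\alpha+\beta)\,\Psi(p-\alpha e,p+\beta e)\,d\alpha\,d\beta\leq\Lambda\gamma(p).$$
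Then $\iint\Psi\rev_g\leq(2\Lambda+o(1))\cR(g)$ as $\epsilon\to0$, uniformly over all partitions $g$.
\end{lemma}

\begin{proof}
There are continuous $\Psi_k$ decreasing to $\Psi$, supported in one compact set disjoint from the diagonal. By Dini's theorem, $\max(\widehat\Psi_k/\gamma,\Lambda)\to\Lambda$ uniformly. So we may assume that $\Psi$ is continuous.

Fix $L>0$. For $N\geq1$, \eqref{subadd} gives
$$\rev_g(x,x+N\epsilon v)\leq\sum_{j=0}^{N-1}\rev_g(x+j\epsilon v,\,x+(j+1)\epsilon v).$$
Multiply by $N\epsilon^3\|v\|^3\gamma(v)\Psi(x,x+N\epsilon v)$, sum over $N$, and integrate over $x\in\R^2$ and $v\in B(L)$.

On the right, substitute $p=x+j\epsilon v$. With $h:=\epsilon\|v\|$ and $e:=v/\|v\|$, we obtain
$$\int_{B(L)}\int\gamma(v)\rev_g(p,p+\epsilon v)\Big[h^2\sum_{j\geq0,\ j'\geq1}(j+j')h\,\Psi(p-jhe,p+j'he)\Big]\,dp\,dv.$$
The bracket is a Riemann sum that converges uniformly to $\widehat\Psi(p,e)$, and it vanishes for $p$ outside a fixed disc. For $p$ in this disc and $v\in B(L)$, \eqref{Kdef} gives $\gamma(p)\gamma(v)=(1+o(1))\epsilon^2K(p,p+\epsilon v)$. So the right side is at most $(\Lambda+o(1))\epsilon\cR(g)/\sqrt{2\pi}$.

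On the left, substitute $y=x+N\epsilon v$. With $\delta:=\epsilon/\|y-x\|$, we obtain
$$\epsilon\iint\Psi(x,y)\rev_g(x,y)\Big[\frac\delta{2\pi}\sum_{N\colon N\delta\geq1/L}(N\delta)^{-4}\exp\Big(-\frac1{2(N\delta)^2}\Big)\Big]\,dx\,dy.$$
This bracket converges to $\frac1{2\pi}\int_0^Lu^2e^{-u^2/2}du$, uniformly on the support of $\Psi$. The limit tends to $1/(2\sqrt{2\pi})$ as $L\to\infty$, which proves the lemma.
\end{proof}

\subsection{Negligible Regions}

For the rest of this section we make the following assumption.

\begin{assumption}\label{as}
We are given a sequence of correlations $\rho\to1$ and partitions $g$ with $d_g\leq16$ and $\gamma(M_g)\to0$.
\end{assumption}

We omit the index of the sequence, and we write $d:=d_g$, $M:=M_g$, $\cR:=\cR(g)$, $\cD:=\cD(g)$ and
$$\cS:=\cR+\cD.$$
Inequalities are asserted for all sufficiently late terms. How late may depend on parameters such as $\eta$ and $\tau$, but $C$ and $c$ remain absolute. A quantity is $o(\cS)$ if, for each $\delta>0$, its absolute value is eventually at most $\delta\cS$.

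\begin{lemma}[\textbf{Negligible Regions}]\label{negl}
Suppose Assumption \ref{as} holds. For each sufficiently small fixed $\eta>0$ and each fixed $\tau>0$,
$$\text{\rm(i)}\ \int_{B(2\eta)}d\,d\gamma\leq C\sqrt\eta\,\cS,\qquad\text{\rm(ii)}\ \int_{\{\|x\|\geq1/\eta\}}d\,d\gamma\leq C\eta\,\cS,\qquad\text{\rm(iii)}\ \int_{\{d\geq\tau\}}d\,d\gamma=o(\cS).$$
\end{lemma}

\begin{proof}
(i) Let $x\in B(2\eta)\cap A_i$ with $g(x)=j\neq i$. In $(i,j)$-coordinates, the rectangle $[1,2]\times(0,d(x))$ has area $d(x)$ and lies in $A_i$. For each $y$ in this rectangle, either $y\in M$ or $(x,y)$ is reversed. Let $\Psi$ be the indicator of $\{\|x\|\leq2\eta,\ 1\leq\|y\|\leq3\}$. Then $\widehat\Psi\leq C\eta1_{B(3)}$. By Lemma \ref{path} and \eqref{bathtub},
$$\int_{B(2\eta)}d\,dx\leq\iint\Psi\rev_g+|M\cap B(2\eta)|\,|M\cap B(3)|\leq C\eta\,\cR+C\sqrt\eta\,\cD.$$

(ii) Put $R:=1/(2\eta)$, which we may assume exceeds $21$. Fix $i\neq j$ and use $(i,j)$-coordinates. By \eqref{depth1}, a point of $A_i\cap\{g=j\}$ with $\|x\|\geq1/\eta$ has $0\leq t\leq16$ and $r\geq R$. Define
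$$w(r):=1_{\{r\geq20\}}\int_0^{16}t\,1_{\{g(r,t)=j\}}\,dt.$$
Then $\int w\,d\gamma_1\leq C\cD$, and it suffices to prove that $\int_R^\infty w\,d\gamma_1\leq C\cS/R$.

By \eqref{depth2}, the label $l$ does not occur in $\{r\geq20\}$. So the pair $((r,t),(r',t'))$ is reversed whenever $r,r'\geq20$, $t'<t$, $g(r,t)=j$ and $g(r',t')\neq j$. Write $X=(\xi,\zeta)$ and $Y=(\xi',\zeta')$. The pairs $(\xi,\xi')$ and $(\zeta,\zeta')$ are independent. The density of $(\zeta,\zeta')$ at $(t,\theta t)$ is at least $c/\epsilon$ when $0<t\leq16$ and $1-\epsilon\leq\theta\leq1$. Hence, for $r,r'\geq20$,
\begin{align*}
\E[\rev_g(X,Y)\mid\xi=r,\ \xi'=r']&\geq\frac c\epsilon\int_{1-\epsilon}^1\int_0^{16}t\big(1_{\{g(r,t)=j\}}-1_{\{g(r',\theta t)=j\}}\big)\,dt\,d\theta\\
&\geq c\big(w(r)-(1+3\epsilon)w(r')\big).
\end{align*}

Let $\psi$ be $0$ on $(-\infty,R-1]$, $1$ on $[R,\infty)$, and linear in between. Multiply the last inequality by $\psi(r')1_{\{r'<r\}}$ and take expectations. Exchanging $\xi$ and $\xi'$ in the negative term gives
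\begin{align*}
C\epsilon\cR&\geq\E\,w(\xi)\big[\psi(\xi')1_{\{\xi'<\xi\}}-(1+3\epsilon)\psi(\xi)1_{\{\xi<\xi'\}}\big]\\
&\geq\E\,w(\xi)\big[\psi(\xi)\sign(\xi-\xi')-|\psi(\xi')-\psi(\xi)|-3\epsilon\big].
\end{align*}
Condition on $\xi=r\geq0$. The mean of $|\psi(\xi')-\psi(r)|$ is at most $\epsilon+(1-\rho)R/\rho\leq2\epsilon$. The mean of $\sign(r-\xi')$ is $\P(|\zeta|\leq\epsilon r/(1+\rho))\geq0$. This probability is at least $\epsilon R/4$ if $r\geq R$ and $\epsilon R\leq1$. So
$$C\cR\geq\frac R4\int_R^\infty w\,d\gamma_1-5\int w\,d\gamma_1,$$
which proves (ii).

(iii) By (ii) and $d\leq16$, it suffices to show that $|\{d\geq\tau\}\cap B(R)|=o(\cS)$ for each fixed $R$. Fix $0<h<\min(\tau,1)/2$. Let $x\in B(R)$ have $d(x)\geq\tau$ and $g(x)=j$. Then $x$ is at distance at least $\tau$ from $A_j$.

The points $y$ in the interior of $x+A_j$ with $h\leq\|y-x\|\leq2h$ form a set of area $\pi h^2$, which is disjoint from $A_j$. If such a point is not in $M$, then $g(y)\neq j$, so $(x,y)$ is reversed. Eventually $|M\cap B(R+1)|\leq h^2$. Let $\Psi$ be $h^{-2}$ times the indicator of $\{\|x\|\leq R,\ h\leq\|y-x\|\leq2h\}$. Then $\widehat\Psi\leq3h1_{B(R+1)}$, and Lemma \ref{path} gives
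$$|\{d\geq\tau\}\cap B(R)|\leq\iint\Psi\rev_g\leq Che^{(R+1)^2/2}\,\cR.$$
Since $h$ can be arbitrarily small, (iii) follows.
\end{proof}

\subsection{The Inequality Along the Rays}

\begin{lemma}[\textbf{Poincar\'e Inequality}]\label{poin}
If Assumption \ref{as} holds, then
$$\cD\leq\frac23\cR+C\sum_{i<j}\mu_{ij}(g)^2+o(\cS).$$
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and let $\tau:=\eta^2$. For $i<j$, let $U_{ij}$ be the rectangle $[\eta,1/\eta]\times[-\tau,\tau]$ in $(i,j)$-coordinates. The three rectangles are disjoint. Let $M_{ij}$ be the set of $x\in U_{ij}$ with $\{f_*(x),g(x)\}=\{i,j\}$, and let $M':=M\setminus\bigcup_{i<j}M_{ij}$. By \eqref{depth1}, every $x\in M'$ satisfies $\|x\|\leq2\eta$, $\|x\|\geq1/\eta$ or $d(x)\geq\tau$. So Lemma \ref{negl} and \eqref{bathtub} give
\begin{equation}\label{rest}
\int_{M'}d\,d\gamma+\gamma(M')^2\leq C\sqrt\eta\,\cS.
\end{equation}

\emph{Step 1: two slices.} Fix $i<j$ and use $(i,j)$-coordinates. Define
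$$F(r):=\int\sign(t)1_{M_{ij}}(r,t)\,dt,\qquad w(r):=\int|t|\,1_{M_{ij}}(r,t)\,dt,$$
and $H(r,r'):=w(r)+w(r')-F(r)F(r')$. A subset of $(0,\infty)$ of length $b$ has first moment at least $b^2/2$. So $F^2\leq2w$, and therefore $0\leq H(r,r')\leq2w(r)+2w(r')$.

On $U_{ij}$, let $\tilde g$ equal $g$ on $M_{ij}$ and $f_*$ elsewhere. It takes only the values $i$ and $j$. We claim that, for $r,r'\in[\eta,1/\eta]$,
\begin{equation}\label{slices}
\int_{-\tau}^\tau\int_{-\tau}^\tau\rev_{\tilde g}((r,t),(r',t'))\,dt\,dt'=H(r,r').
\end{equation}
Let $u(t):=1_{\{\tilde g(r,t)=i\}}$ and $u'(t'):=1_{\{\tilde g(r',t')=i\}}$. Then $\int u\,dt=\tau-F(r)$ and $\int tu\,dt=\tau^2/2-w(r)$, and likewise for $u'$. Almost everywhere,
$$2\rev_{\tilde g}=(u-u')^2-\sign(t-t')(u-u').$$
The two terms on the right integrate to $2\tau^2-2F(r)F(r')$ and $2\tau^2-2w(r)-2w(r')$. This proves \eqref{slices}.

\emph{Step 2: averaging over the slices.} Let $\xi,\xi'$ be standard real Gaussians with correlation $1/2$. The even function $F(|\cdot|)$ has no Hermite component of degree one, so
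$$\E F(|\xi|)F(|\xi'|)\leq(\E F(|\xi|))^2+\tfrac14\E F(|\xi|)^2\leq(\E F(|\xi|))^2+\tfrac12\E w(|\xi|).$$
Let $\Sigma:=\{(r,r')\in[\eta,1/\eta]^2\colon|r-r'|\geq\eta\}$. The function $w$ vanishes outside $[\eta,1/\eta]$. Given $|\xi|\in[\eta,1/\eta]$, the probability that $(|\xi|,|\xi'|)\notin\Sigma$ is at most $C\eta$. Hence
\begin{equation}\label{gap}
\E\,(H1_\Sigma)(|\xi|,|\xi'|)\geq\big(\tfrac32-C\eta\big)\E w(|\xi|)-(\E F(|\xi|))^2.
\end{equation}
The density of $|\xi|$ is $2\gamma_1(r)=2\sqrt{2\pi}\,e^{t^2/2}\gamma(r,t)$. It follows that
\begin{gather}
\E w(|\xi|)\geq2\sqrt{2\pi}\int_{M_{ij}}d\,d\gamma,\label{mass}\\
(\E F(|\xi|))^2\leq C\big(|\mu_{ij}(g)|+\gamma(M')+\tau^2\gamma(M)\big)^2\leq C\mu_{ij}(g)^2+C\sqrt\eta\,\cS.\label{mean}
\end{gather}
The last inequality uses \eqref{rest} and \eqref{bathtub}.

\emph{Step 3: paths.} Let $\varphi$ be the density of $(|\xi|,|\xi'|)$. For $x=(r,t)$ and $y=(r',t')$ in $U_{ij}$, put $\Psi_{ij}(x,y):=(\varphi1_\Sigma)(r,r')$. Put $\Psi_{ij}=0$ outside $U_{ij}\times U_{ij}$.

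Let $p=(p_1,p_2)$, and let $e=(e_1,e_2)$ be a unit vector. Then $\widehat\Psi_{ij}(p,e)=0$ unless $p\in U_{ij}$ and $|e_2|\leq2\eta|e_1|$. In that case, changing variables from $(\alpha,\beta)$ to $(r,r')$ gives
$$\widehat\Psi_{ij}(p,e)\leq|e_1|^{-3}\,\E\big[(|\xi'|-|\xi|)1_{\{|\xi|<p_1<|\xi'|\}}\big].$$
By antisymmetry, the event $\{|\xi|>p_1,\ |\xi'|>p_1\}$ contributes nothing to the mean of $|\xi'|-|\xi|$. Also $\E[\,|\xi|\mid\xi']\geq|\xi'|/2$. So the last expectation equals
$$\E\big[(|\xi'|-|\xi|)1_{\{|\xi'|>p_1\}}\big]\leq\tfrac12\E\big[|\xi'|1_{\{|\xi'|>p_1\}}\big]=\gamma_1(p_1).$$
Thus $\widehat\Psi_{ij}(p,e)\leq(1+C\eta)\sqrt{2\pi}\,\gamma(p)1_{U_{ij}}(p)$. The rectangles are disjoint, so Lemma \ref{path} applied to $\sum_{i<j}\Psi_{ij}$ gives
\begin{equation}\label{routed}
\sum_{i<j}\iint\Psi_{ij}\rev_g\leq(2\sqrt{2\pi}+C\eta)\cR.
\end{equation}

On $U_{ij}$, the maps $g$ and $\tilde g$ differ only where $g=l$. There $d\geq\eta/2$ by \eqref{depth2}, so this set has area $o(\cS)$ by Lemma \ref{negl}(iii). By \eqref{slices}, the left side of \eqref{gap} is therefore at most $\iint\Psi_{ij}\rev_g+o(\cS)$. Sum \eqref{gap} over $i<j$, and use \eqref{rest}, \eqref{mass}, \eqref{mean} and \eqref{routed}. We get
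$$3\sqrt{2\pi}\,\cD\leq2\sqrt{2\pi}\,\cR+C\sum_{i<j}\mu_{ij}(g)^2+C\sqrt\eta\,\cS.$$
Since $\eta$ can be arbitrarily small, the proof is complete.
\end{proof}

\section{Proof of Main Theorem}\label{secmain}

\begin{proof}[Proof of Theorem \ref{planar}]
Suppose the theorem is false. Then there are $\rho_k\to1$ and balanced partitions $f_k$ such that, at correlation $\rho_k$,
\begin{equation}\label{contra}
\cE(f_k)-\cE(f_*)<\frac\epsilon k\min_{O\in O(2)}\gamma(M_{f_k\circ O})^2.
\end{equation}
Composing $f_k$ with an orthogonal map changes neither side. By \eqref{sector} and Lemma \ref{compact}, we may pass to a subsequence and assume that $\gamma(M_{f_k})\to0$ and $\mu_{ij}(f_k)=0$ for all $i,j$.

Write $f=f_k$. Let $g$ be given by Lemma \ref{trunc}, and put $\beta:=\gamma(\{g\neq f\})$. Then $M_g\subseteq M_f$, so Assumption \ref{as} holds. Also $\beta\to0$ and $|\mu_{ij}(g)|\leq\beta$.

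By Lemma \ref{negl}(iii), $\gamma(\{d_g\geq1\})=o(\cS)$. We also have $\int\vartheta\,d_g\,dx=o(\cS)$. To see this, fix a small $\eta$. The disc $B(2\eta)$ contributes at most $C\sqrt\eta\,\cS$, by Lemma \ref{negl}(i). Outside this disc, the first term of $\vartheta$ is supported in $\{d_g\geq\eta/5\}\cap B(160)$, so it contributes $o(\cS)$ by Lemma \ref{negl}(iii). The second term of $\vartheta$ is $o(1)\gamma(x)$ uniformly outside the disc, so it contributes $o(1)\cD$.

Lemmas \ref{trunc} and \ref{calib} now give
$$\frac{\cE(f)-\cE(f_*)}\epsilon\geq\beta+\sqrt{\frac2\pi}\Big(\frac34\cR-\cD\Big)-o(\cS).$$
By Lemma \ref{poin},
$$\frac34\cR-\cD=\frac1{20}\cS+\frac{21}{20}\Big(\frac23\cR-\cD\Big)\geq\frac1{20}\cS-C\beta^2-o(\cS).$$
Finally, $\gamma(M_f)^2\leq2\beta^2+2\gamma(M_g)^2\leq C(\beta+\cD)$ by \eqref{bathtub}. So, for all large $k$,
$$\frac{\cE(f)-\cE(f_*)}\epsilon\geq\frac\beta2+\frac{\cS}{30}\geq c\,\gamma(M_f)^2.$$
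This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho_0$ be as in Theorem \ref{planar}, and let $\rho\in(\rho_0,1)$. By Theorem \ref{dimred}, Problem \ref{prob} has a maximizer. After a rotation, every maximizer has the form $\Omega_i=\Omega_i'\times\R^{n-2}$, up to measure zero. Taking the product with $\R^{n-2}$ changes neither Gaussian measure nor noise stability. So the planar sets $\Omega_i'$ have measure $1/3$, and their total noise stability is at least that of the sectors. By Theorem \ref{planar}, they are an orthogonal image of the sectors, up to measure zero. This proves the inequality and its equality case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plur}]
Isaksson and Mossel \cite[Theorem 1.10 and Section 7]{IM12} deduce the Plurality is Stablest Conjecture from the Standard Simplex Conjecture by an invariance principle, which keeps $m$ and $\rho$ fixed. That is, if Conjecture \ref{conj} holds for $m=3$ and a given $\rho\in(0,1)$ in every dimension $n\geq2$, then the conclusion of Corollary \ref{plur} holds for that $\rho$. Theorem \ref{main} supplies this hypothesis.
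\end{proof}

\section{A Closing Remark}

In view of \cite{HMN16}, the proof must break down for unequal measures. It does so at \eqref{odd}. That identity requires the reflection in each interface to preserve the Gaussian measure, which forces the junction to be at the origin. For a junction placed elsewhere, the term $\cJ_{K-W}$ would in general be of first order in the displacement of the interfaces, whereas $\cD$ is of second order.

The assumption $m=3$ enters through \eqref{super} and \eqref{Tbound}. In the plane, almost every pair of points is an edge of a triangle whose translates almost never meet three different sectors. We do not know a substitute for these triangles at a junction of four or more sets.

\end{document}
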